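\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[breaklinks]{hyperref}
\usepackage{cleveref}

\newcommand{\ex}{\mathrm{ex}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{quest}[thm]{Question}

\newcommand{\FF}{\boldsymbol{F}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\GF}{\mathbb F}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\su}{\mathsf s}

\title{Semicomputable numbers as Tur\'an exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A real number $\alpha$ is the Tur\'an exponent of a family $\mathcal F$ of graphs if $\mathrm{ex}(n,\mathcal F)=n^{\alpha+o(1)}$. Bukh and Conlon showed that every rational number in $[1,2]$ is the exponent of a finite family, and Erd\H{o}s and Simonovits conjectured that finite families have no other exponents.

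In this paper, we show that there is $\varepsilon>0$ such that every number in $(3/2-\varepsilon,3/2)$ that can be approximated from below by an algorithm is the Tur\'an exponent of a finite family of bipartite graphs. In particular, all algebraic numbers in this interval occur, and there is a finite family whose exponent exists but is not computable. The same holds for finite families of $1$-dimensional simplicial complexes.
\end{abstract}

\maketitle

\section{Introduction}

For a family $\cF$ of graphs, the \emph{Tur\'an number} $\ex(n,\cF)$ is the largest number of edges in an $n$-vertex graph containing no member of $\cF$ as a subgraph. We call $\alpha$ the \emph{exponent} of $\cF$ if $\ex(n,\cF)=n^{\alpha+o(1)}$. The same definitions apply to hypergraphs and to simplicial complexes, where edges of all sizes are counted.

The simplicial problem was studied systematically by Conlon, Piga, and Sch\"ulke~\cite{CPS}. Axenovich, Gerbner, Liu, and Patk\'os~\cite{AGLP} asked for which real $t$ there is a $(k-1)$-dimensional complex $\FF$ with $\ex(n,\FF)=\Theta(n^t)$. They realised $k-1/2$ and all integers $t\geq k-1$, and Liu~\cite{Liu} added $k-2/3$ and $k-4/5$. Their question is modelled on the classical problem of deciding which real numbers are exponents of graphs and hypergraphs, and it is the graph case of that problem that we address here.

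The rational side is now understood. Bukh and Conlon~\cite{BC} proved that every rational number in $[1,2]$ is the exponent of a finite family of graphs, and it was recently shown that one graph suffices, see~\cite{AB,C+}. In the other direction, Erd\H{o}s and Simonovits conjectured that every finite family containing a bipartite graph satisfies $\ex(n,\cF)=(c+o(1))n^\alpha$ with $c>0$ and $\alpha$ rational, see~\cite[Conjecture~1.6]{FS}. For hypergraphs the order of magnitude need not be a power of $n$~\cite{FG,RS}, but in those examples the limit of $\log\ex(n,\cF)/\log n$ is an integer.

There are only countably many finite families, so not every real number is an exponent. Our main result shows that, on an interval, essentially every number that one can name is. A real number is \emph{lower semicomputable} if it is the supremum of a computable sequence of rational numbers. This class contains all computable numbers, such as the real algebraic numbers, $\pi$ and $e$, and also numbers that are not computable.

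\begin{thm}\label{thm:main}
There is $\varepsilon>0$ such that for every lower semicomputable $\alpha\in(3/2-\varepsilon,3/2)$ there is a finite family $\cF$ of connected bipartite graphs with
\[n^{\alpha-o(1)}\leq\ex(n,\cF)=O(n^\alpha).\]
\end{thm}

Thus the conjecture of Erd\H{o}s and Simonovits cannot be repaired by allowing algebraic exponents, or even computable ones. Undecidability is known for linear inequalities between homomorphism densities~\cite{HN}. By \Cref{thm:main}, it already appears in the order of magnitude of an ordinary Tur\'an number.

\begin{cor}\label{cor:undecidable}
There is a finite family $\cF$ of bipartite graphs whose exponent exists and is not computable. For this fixed family, no algorithm decides, given a rational number $r$, whether $\ex(n,\cF)=O(n^r)$.
\end{cor}

For simplicial complexes we obtain the following.

\begin{cor}\label{cor:complexes}
Every $\alpha$ as in \Cref{thm:main} is the exponent of a finite family of $1$-dimensional simplicial complexes.
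\end{cor}

Note that these results concern finite families, and that the lower bound has an $o(1)$ in the exponent. They do not settle the question from~\cite{AGLP} in its original form, which asks for a single complex and the exact order.

Our extremal graphs are incidence graphs of sets of points and lines over fields of characteristic $3$, and $\cF$ consists of all small connected bipartite graphs that occur in none of them. The proof has three parts. We first show that finitely many algebraic conditions can force a subset of $F^2$ to have at most $|F|^{2-\delta}$ elements, for a prescribed $\delta$. For this, a run of a Turing machine is stored in one element of $F$, using the encoding of Trakhtenbrot~\cite{Tr}. These conditions refer to coordinates and to constants, which a graph does not have, so in the second part we hide them in the symmetries of a random set of points. Lastly, we prove that a dense graph which locally embeds in projective planes yields an actual finite field. This part is a local version of the sum-product arguments of Katz and Tao~\cite{KT} and of Bourgain, Katz, and Tao~\cite{BKT}, and it uses Ruzsa's sumset calculus as presented in~\cite{TV}. The idea of expressing algebra by incidences goes back to von Staudt, see also~\cite{Mn}.

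The paper is organised as follows. \Cref{sec:notation,sec:prelim} contain definitions and auxiliary results. The three parts above are carried out in \Cref{sec:triples,sec:frames,sec:field}. We combine them in \Cref{sec:proof}, and close with open problems in \Cref{sec:conclusion}.

\section{Notations and definitions}\label{sec:notation}

All fields have characteristic $3$. Points of the projective plane over a field are non-zero column vectors up to scalars, lines are non-zero row vectors up to scalars, and a line $\omega$ contains a point $z$ if $\omega z=0$. An invertible matrix $g$ acts as the projective transformation $z\mapsto gz$, $\omega\mapsto\omega g^{-1}$.

A \emph{triple} $(F,c,A)$ consists of a finite field $F$, a vector $c=(c_1,c_2,c_3)\in F^3$, and a set $A\subseteq F^2$. A \emph{configuration} $(F,P,L)$ consists of a finite field $F$, a set $P$ of points, and a set $L$ of lines of the plane over $F$. Its \emph{incidence graph} is the bipartite graph on $P\cup L$ given by containment. Its \emph{dual} is obtained by transposing all vectors and exchanging the two sets. In both cases we write $q=|F|$.

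A \emph{pattern} is a sentence built by means of $\wedge$, $\vee$ and $\exists$ from polynomial equations and inequations over $\GF_3$ and from \emph{membership statements}. Variables range over $F$. For triples, the polynomials may involve $c_1,c_2,c_3$, and the membership statements have the form $(x,y)\in A-A$. For configurations, a membership statement says that three variables represent a point of $P$, or a line of $L$. Membership statements are never negated, so a pattern remains true when $A$, $P$ or $L$ is enlarged. The \emph{length} of a pattern is its number of symbols.

Let $\Gamma$ be a bipartite graph whose two parts are called points and lines. A \emph{realisation} of $\Gamma$ is an injective map into the plane over some finite field that sends points to points, lines to lines, and edges to incident pairs. Its image is a configuration.

\section{Preliminary results}\label{sec:prelim}

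\begin{lem}\label{lem:pigeon}
Let $X_1,\dots,X_m$ be non-empty subsets of a finite abelian group $V$. Then
\begin{enumerate}[(a)]
\item $\left|\bigcap_{i}(X_i-X_i)\right|\geq|X_1|\cdots|X_m|/|V|^{m-1}$;
\item $|(X_1-X_1)\cap(X_2-X_2)|\geq|X_1||X_2|/|X_1+X_2|$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take a largest fibre of the map $(x_1,\dots,x_m)\mapsto(x_2-x_1,\dots,x_m-x_1)$ on $X_1\times\dots\times X_m$. Subtracting one of its elements from each of its elements gives distinct tuples $(t,\dots,t)$ with $t$ in every $X_i-X_i$. For (b), do the same with $(x_1,x_2)\mapsto x_1+x_2$.
\end{proof}

The next lemma is the standard encoding of computations by finite structures.

\begin{lem}[{\cite{Tr}, see also~\cite[Chapter~9]{Lib}}]\label{lem:trakh}
Let $\cW$ be a recursively enumerable set of non-empty words over a finite alphabet $\cK$. There is a universal first-order sentence $\Phi$, in a finite signature containing a constant $o$, a unary function $\su$ and unary relations $Q_k$ for $k\in\cK$, with the following properties.
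\begin{enumerate}[(i)]
\item Every finite model of $\Phi$ spells a word $k_1\dots k_p\in\cW$. That is, the elements $e_j=\su^{j-1}(o)$, $j\in[p]$, are distinct, $\su(e_p)=e_p$, and $Q_k$ holds exactly at the elements $e_j$ with $k_j=k$.
\item Every word of $\cW$ is spelled by models of all sufficiently large sizes.
\end{enumerate}
\end{lem}

Indeed, one writes down that the domain is linearly ordered, that the relations $Q_k$ spell a word on an initial segment, and that some binary relations record an accepting run on this word of a fixed Turing machine recognising $\cW$. Existential quantifiers are then replaced by Skolem functions.

We also use three known results about graphs.

\begin{lem}[{\cite[Corollary~6.20]{TV}}]\label{lem:bsg}
There is an absolute constant $C$ such that the following holds for $K\geq2$. If a bipartite graph with parts $Y,Y'$ has at least $|Y||Y'|/K$ edges, then there are $A\subseteq Y$ and $B\subseteq Y'$ with $|A|\geq|Y|/K^C$ and $|B|\geq|Y'|/K^C$, such that all $a\in A$ and $b\in B$ are joined by at least $|Y||Y'|/K^C$ walks of length $3$.
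\end{lem}

\begin{lem}[\cite{Hae}]\label{lem:mixing}
A configuration $(F,P,L)$ has at most $|P||L|/q+\sqrt{q|P||L|}$ incidences.
\end{lem}

\begin{lem}[{\cite{CJMM}, in the form stated in~\cite{C+}}]\label{lem:regular}
For every $\alpha\in(1,2)$ there is $\eta>0$ such that the following holds for every $C>0$ and all sufficiently large $n$. Every $n$-vertex graph with at least $Cn^\alpha$ edges has a regular subgraph with $m\geq n^\eta$ vertices and at least $\eta Cm^\alpha$ edges.
\end{lem}

\section{Subsets of $F^2$ with a prescribed exponent}\label{sec:triples}

In this section and the next, we fix $\delta\in(0,1/100]$ such that $-\delta$ is lower semicomputable.

\begin{prop}\label{prop:triples}
There are a class $\cM$ of triples and an integer $N_0$ such that the following hold.
\begin{enumerate}[(i)]
\item For every $\delta'>\delta$ there is an infinite arithmetic progression of integers $r$ for which $\cM$ contains a triple with $q=3^r$ and $|A|\geq q^{2-\delta'}$.
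\item Every triple with $|A|>q^{2-\delta}$ satisfies a pattern of length at most $N_0$ that no member of $\cM$ satisfies.
\end{enumerate}
\end{prop}

Let $M=\lfloor1/\delta\rfloor+1$ and $\rho=(\delta-1/M)^{-1}$. Then $1<M\delta\leq1+\delta$, and $\rho$ is a lower semicomputable number larger than $5$. Let $\cK=\{4,5,\dots,\lceil\rho\rceil+2\}$. We extend every word $k_1\dots k_p$ over $\cK$ by putting $k_j=k_p$ for $j>p$, and let $\cW$ be the set of words with
\begin{equation}\label{eq:words}
\sum_{j\geq1}2^{-j}k_j<\rho.
\end{equation}
This set is recursively enumerable. Let $\Phi$ be given by \Cref{lem:trakh}, and add one more unary function symbol $\lambda$ to its signature.

\subsection{Storing a structure in a field element}
For a suitable fixed $h$, a structure of this signature on a finite field $E$ can be described by one function $R:E^h\to E$. To do so, we label the symbols by distinct tuples over $\GF_3$ of the same length. A function symbol is evaluated by applying $R$ to its label followed by its arguments and then by zeros. A relation is declared to hold when the corresponding value of $R$ is $0$. Every structure on $E$ is described by some $R$.

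Now let $\tau$ be an automorphism of a finite field $F$, with fixed field $E$, and let $c_1,c_2\in F$. Suppose that
\begin{equation}\label{eq:readable}
\tau(c_1)\neq c_1\qquad\text{and}\qquad\tau(z)-z\neq1\ \text{ for all }z\in F.
\end{equation}
The $E$-linear map $z\mapsto\tau(z)-z$ has kernel $E$, so its image is a hyperplane, and this hyperplane is complementary to $E$. Hence, for all $e_0,\dots,e_{h-1}\in E$ there is a unique $e\in E$ such that
\begin{equation}\label{eq:read}
c_2=\bigl(e+\tau(z)-z\bigr)\prod_{i=0}^{h-1}\bigl(\tau^i(c_1)-e_i\bigr)\qquad\text{for some }z\in F.
\end{equation}
We put $R(e_0,\dots,e_{h-1})=e$ and call the structure described by $R$ the \emph{stored structure}.

\begin{lem}\label{lem:store}
Let $|E|=m$, let $F$ be an extension of $E$ whose degree is at least $m^h$ and is not divisible by $3$, and let $\tau(x)=x^m$. Then every structure on $E$ is the stored structure for some $c_1,c_2\in F$ satisfying~\eqref{eq:readable}.
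\end{lem}
\begin{proof}
Let $c_1$ generate $F$ over $E$. The image of $z\mapsto\tau(z)-z$ is the kernel of the trace from $F$ to $E$, so~\eqref{eq:readable} holds. Up to the non-zero factor $[F:E]$, the value $R(e_0,\dots,e_{h-1})$ is the trace of $c_2/\prod_i(\tau^i(c_1)-e_i)$. As the trace form is non-degenerate, it suffices to show that the $m^h$ elements $1/\prod_i(\tau^i(c_1)-e_i)$ are linearly independent over $E$.

After clearing denominators, they become the values at $X_i=c_1^{m^i}$ of the polynomials $\prod_i\prod_{e\neq e_i}(X_i-e)$. These form a basis of the polynomials of degree less than $m$ in each variable. The monomials of such degrees are sent to $1,c_1,\dots,c_1^{m^h-1}$, which are linearly independent.
\end{proof}

\subsection{The class $\cM$}
Choose $a=2^{p-1}$ and an integer $b$ not divisible by $3$ with $5\leq b/a<\rho$. Let $x_0=0$, and for $j\geq1$ define integers $k_j$ and $x_j$ by
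\begin{equation}\label{eq:digits}
x_j=2x_{j-1}+b-k_ja,\qquad0\leq x_j<a.
\end{equation}
Then $k_j\in\cK$. Since $x_j\equiv(2^j-1)b\pmod a$, we have $x_j=x_{p-1}$ and $k_j=k_p$ for all $j\geq p$. Dividing~\eqref{eq:digits} by $2^j$ and summing gives $\sum_j2^{-j}k_j=b/a$. Thus $k_1\dots k_p\in\cW$.

Fix a finite field $E$ of size $m$ such that $M$ divides $[E:\GF_3]$, there is $\xi\in E^*$ of order $b$, and $m$ is large enough for \Cref{lem:trakh}(ii). Take a model of $\Phi$ on $E$ that spells $k_1\dots k_p$, and put $\lambda(e_j)=\xi^{x_{j-1}}$ for $j\in[p]$, with arbitrary values elsewhere.

Let $F$ be any extension of $E$ whose degree is at least $m^h$ and congruent to $b$ modulo $3b$. Let $\tau(x)=x^m$, and choose $c_1,c_2$ that store our structure. Since $\xi$ has norm $1$, Hilbert's Theorem~90 gives $\gamma\in F^*$ with $\tau(\gamma)=\xi\gamma$. We put $c_3=\gamma^a$.

We have $\gamma^b\in E$, and $1,\gamma,\dots,\gamma^{b-1}$ is a basis of $E(\gamma)$ over $E$. Therefore $F=\bigoplus_{i\in\mathbb Z_b}\gamma^iV$ for some $E$-subspace $V$. For $I\subseteq\mathbb Z_b$ let $U(I)=\bigoplus_{i\notin I}\gamma^iV$. Then
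\[U(I)\cap U(I')=U(I\cup I'),\qquad U(I)+U(I')=U(I\cap I'),\qquad\beta U(I)=U(I+x)\ \text{ for }\beta\in E^*\gamma^x.\]

Finally, let $q=3^r$ and take a normal basis $(\nu^{3^i})_{i\in\mathbb Z_r}$ of $F$ over $\GF_3$. Let $W$ be the $\GF_3$-span of the basis vectors with $M\nmid i$. Then $|W|=q^{1-1/M}$, and $y=0$ is the only element such that $y,y^3,\dots,y^{3^{M-1}}$ all lie in $W$. Define
\[A=\{(x,y):\,x\in U([0,a)),\ y-\tau(x)\in W\}.\]
This is an additive group of size $q^{2-a/b-1/M}$. Let $\cM$ be the class of all triples $(F,c,A)$ obtained in this way. As $b/a$ can be arbitrarily close to $\rho$, \Cref{prop:triples}(i) holds.

In any triple, we write $\zeta=c_3$ and let $D$ be the set of first coordinates of the elements of $A-A$. A pair $(x,y)$ is \emph{special} if $(x^{3^i},y^{3^i})\in A-A$ for all $0\leq i<M$.

\begin{lem}\label{lem:members}
Every member of $\cM$, with its automorphism $\tau$, has the following properties.
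\begin{enumerate}[(M1)]
\item Every special pair $(x,y)$ satisfies $y=\tau(x)$.
\item Condition~\eqref{eq:readable} holds, $\zeta\neq0$, and $\mu=\tau(\zeta)/\zeta$ is fixed by $\tau$.
\item The stored structure satisfies $\Phi$ and $\lambda(o)=1$, and $Q_k(e)$ implies $\lambda(\su(e))=\lambda(e)^2\mu^{-k}$.
\item Suppose that $Q_k(e)$ holds, $\beta\neq0$, and $\tau(\beta)=\lambda(e)\beta$. Put $\beta'=\beta^2\zeta^{-k}$, $\eta=\zeta/\beta$, $\eta'=\zeta/\beta'$ and $Y=D\cap\eta D$. Then
\[(Y-Y)\ \cap\ \zeta\eta(Y-Y)\ \cap\ \bigcap_{i=0}^{k-5}\zeta^{2+i}\eta^2D\ \cap\ \zeta^{-1}(D+\eta'D)=\{0\}.\]
\end{enumerate}
\end{lem}
\begin{proof}
If $(x,y)$ is special, then $(y-\tau(x))^{3^i}\in W$ for all $i<M$, which gives (M1). Property (M2) holds with $\mu=\xi^a$, and (M3) follows from~\eqref{eq:digits}.

In (M4) we have $e=e_j$ and $k=k_j$ for some $j\in[p]$. Write $x=x_{j-1}$ and $x'=x_j$. Then $\beta\in E^*\gamma^x$ and $\beta'\in E^*\gamma^{x'}$, while $D=U([0,a))$. The first two sets in the intersection are $U([0,2a-x))$ and $U([2a-x,4a-2x))$. The next $k-4$ sets correspond to consecutive intervals of length $a$ that cover $[4a-2x,ka-2x)$. Moreover, $D+\eta'D=U([a-x',a))$, so the last set is $U([b-x',b))$. Since $b-x'=ka-2x$, these intervals cover $\mathbb Z_b$.
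\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of \Cref{prop:triples}(ii)]
Let $(F,c,A)$ be a triple with $|A|>q^{2-\delta}$. Suppose that every pattern of length at most $N_0$ that it satisfies is also satisfied by a member of $\cM$. Then a statement that holds throughout $\cM$, and whose negation is a short pattern, holds in $(F,c,A)$. We apply this to a fixed finite list of statements, which determines $N_0$.

We first construct $\tau$. By \Cref{lem:pigeon}(a) in the group $F^2$, there are more than $q^{2-M\delta}>\sqrt q$ special pairs. Two distinct special pairs differ in both coordinates, since this holds in $\cM$ by (M1). Let $T(z,z')$ be the existential formula saying that there are special pairs $(x_i,y_i)$, $i\in[4]$, with $x_3\neq x_4$, $y_3\neq y_4$ and
\[z=\frac{x_1-x_2}{x_3-x_4},\qquad z'=\frac{y_1-y_2}{y_3-y_4}.\]
For each $z\in F$, the map $(x,x')\mapsto x-zx'$ is not injective on pairs of first coordinates of special pairs, so $T(z,z')$ holds for some $z'$. In a member of $\cM$, the formula $T(z,z')$ implies $z'=\tau(z)$. Hence, in $\cM$ the relation $T$ is single-valued, respects sums and products, and can relate $1$ only to $1$. The negations of these statements are patterns, so the statements hold in $(F,c,A)$. Thus $T$ is the graph of an automorphism $\tau$ of $F$.

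We may now use $\tau$ in patterns. Indeed, a pattern that uses $\tau$ and is true in $(F,c,A)$ can be rewritten with $T$, and any witness for the rewritten pattern in a member of $\cM$ is a witness for the original one there. It follows that (M2) holds in $(F,c,A)$. So the stored structure is defined, and by~\eqref{eq:read} the graph of $R$ is given by an existential formula. Since $\Phi$ is universal, the negations of (M3) and (M4) are patterns as well. Hence (M3) and (M4) hold in $(F,c,A)$.

Let $Z=\{y:(x,y)\in A\}$ for some fixed $x$. The only special pair with first coordinate $0$ is $(0,0)$, so \Cref{lem:pigeon}(a) gives $|Z|^M\leq q^{M-1}$. Therefore the set $X$ of first coordinates of $A$ has size $q^{1-u}$ with $u<\delta-1/M=1/\rho$. Note that $D=X-X$.

By (M3), the stored structure spells a word in $\cW$. Let $(k_j)_{j\geq1}$ be its extension, and put $\beta_0=1$ and $\beta_j=\beta_{j-1}^2\zeta^{-k_j}$. By induction, $\tau(\beta_j)=\lambda(\su^j(o))\beta_j$ for all $j\geq0$. Let $\eta_j=\zeta/\beta_j$, and define $g_j\in[0,1]$ by $|X+\eta_jX|=q^{1-g_j}$.

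For $j\geq1$ we apply (M4) with $e=\su^{j-1}(o)$ and $\beta=\beta_{j-1}$. By \Cref{lem:pigeon}(b), the set $Y$ has at least $q^{1-(2u-g_{j-1})}$ elements. The sets in (M4) are the difference sets of two dilates of $Y$, of $k_j-4$ dilates of $X$, and of one dilate of $X+\eta_jX$. As they meet only in $0$, \Cref{lem:pigeon}(a) yields $2(2u-g_{j-1})+(k_j-4)u+g_j\geq1$, that is,
\[k_ju+g_j-2g_{j-1}\geq1.\]
We multiply by $2^{-j}$ and sum over $j\geq1$. The terms $g_j$ telescope, and we obtain $u\sum_j2^{-j}k_j\geq1+g_0\geq1$. This contradicts~\eqref{eq:words} and $u<1/\rho$.
\end{proof}

\section{Hiding the coordinates in a set of points}\label{sec:frames}

In this section we remove the coordinates and the constants from \Cref{prop:triples}.

\begin{prop}\label{prop:configurations}
There are a class $\cC$ of configurations, closed under projective transformations, and constants $N_1,C_1$ such that the following hold.
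\begin{enumerate}[(i)]
\item For every $\delta'\in(\delta,1)$ there is an infinite arithmetic progression of integers $r$ such that, with $q=3^r$ and $m=\lfloor q^{2-\delta'}\rfloor$, some member of $\cC$ contains $m$ points and $m$ lines with at least $m^2/q$ incidences.
\item Every configuration with $|P|,|L|\geq C_1q^{2-\delta}$ satisfies a pattern of length at most $N_1$ that no member of $\cC$ satisfies.
\end{enumerate}
\end{prop}

\subsection{Frames}
A \emph{frame} over a field $F$ is a pair $(J,c)$, where $J$ is a $3\times3$ matrix with $J^3=0\neq J^2$ and $c\in F^3$. We put
\[f_c(t)=t^3+c_1t^9+c_2t^{27}+c_3t^{81},\qquad\theta_J(t,u)=I+tJ+(u-t^2)J^2.\]
In characteristic $3$ we have $\theta_J(t,u)\theta_J(t',u')=\theta_J(t+t',u+u')$. The group of these matrices acts simply transitively on the points $z$ with $J^2z\neq0$, and on the lines $\omega$ with $\omega J^2\neq0$. Since $f_c$ is additive,
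\[\Pi_{J,c}=\{\theta_J(t,f_c(t)):\,t\in F\}\]
is a subgroup, which we also regard as a subgroup of $\PGL_3(F)$.

We say that $(J,c)$ \emph{fits} invertible matrices $g_0,\dots,g_5$ if there are $t_1,\dots,t_5$, linearly independent over $\GF_3$, such that $g_ig_0^{-1}$ is proportional to $\theta_J(t_i,f_c(t_i))$ for all $i\in[5]$.

\begin{lem}\label{lem:unique}
Over any field, at most one frame fits $g_0,\dots,g_5$, and the $t_i$ are unique. In particular, if the $g_i$ have entries in a finite field $F$ and a frame over its algebraic closure fits them, then this frame and the $t_i$ are defined over $F$.
\end{lem}
\begin{proof}
Suppose that $(J,c)$ and $(J',c')$ both fit, with parameters $t_i$ and $t_i'$. Proportional unipotent matrices are equal, and $\theta=\theta_J(t,u)$ determines $tJ+uJ^2=(\theta-I)+(\theta-I)^2$. Hence
\[X_i:=t_iJ+f_c(t_i)J^2=t_i'J'+f_{c'}(t_i')J'^2\qquad\text{for }i\in[5].\]
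As $t_1,t_1'\neq0$, both $J,J^2$ and $J',J'^2$ are bases of the span of $X_1,X_1^2$. So $J=\mu J'+\beta J'^2$ with $\mu\neq0$. It follows that $t_i'=\mu t_i$ and $f_{c'}(\mu t_i)=\beta t_i+\mu^2f_c(t_i)$. The additive polynomial $f_{c'}(\mu t)-\beta t-\mu^2f_c(t)$ has degree at most $81$ and at least $3^5$ roots, so it is zero. Its coefficients give $\beta=0$, $\mu^3=\mu^2$, and then $c=c'$. The last statement follows since the frame and the $t_i$ are fixed by the Galois group.
\end{proof}

By Chevalley's theorem, the existence of a fitting frame over the algebraic closure is equivalent to a fixed quantifier-free condition on the entries of $g_0,\dots,g_5$. By \Cref{lem:unique}, over every finite field $F$ this condition says that a frame over $F$ fits.

\subsection{Evasive sets}
Let $s=\lfloor7.5/\delta\rfloor$, so that $\delta s\leq7.5$ and $\delta(s-36)>7.1$. In affine coordinates $(t,v)$ let $\varphi_c=v+t^2-f_c(t)$, regarded as a rational function on the projective plane. The functions $\varphi_c\circ g$, with $g$ an invertible matrix, form a family with $12$ parameters. We evaluate them only outside their line of poles. For points $p_1,\dots,p_s$, consider the following two conditions over an algebraically closed field.
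\begin{enumerate}[(G1)]
\item Every function of the family that is defined at all $p_i$ takes at least $s-12$ distinct values on them.
\item Two distinct functions of the family agree at no more than $24$ of the $p_i$.
\end{enumerate}

Both hold if the $2s$ affine coordinates of the $p_i$ are algebraically independent over $\GF_3$. Indeed, if a function takes $m$ values, then each $p_i$ lies on a curve defined over the field generated by the $12$ parameters and the $m$ values. Comparing transcendence degrees gives $2s\leq12+m+s$. Similarly, if two distinct functions agree at $m$ of the points, then $2m\leq24+m$.

The tuples violating (G1) or (G2) form a constructible set over $\GF_3$, and we have just seen that it is not dense. So there is a non-zero polynomial $\Delta$ over $\GF_3$ in $2s$ variables that vanishes on it. We call $(p_1,\dots,p_s)$ \emph{generic} if all $p_i$ are affine points and $\Delta$ does not vanish at their coordinates.

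Let $m_1=21s$ and $m_0=(s^2m_1)^{25}$. A set $P$ of points over a finite field $F$ is \emph{evasive} for a frame $(J,c)$ if, for every generic tuple over $F$, the set
\[\{g\in\PGL_3(F):\,gp_i\in P\text{ for all }i\in[s]\}\]
is covered by at most $m_0$ cosets $\Pi_{J,c}\,g$.

\begin{lem}\label{lem:evasive}
If $q$ is sufficiently large, then every frame over $F$ has an evasive set of at least $q^{2-\delta}/2$ points $z$, all with $J^2z\neq0$.
\end{lem}
\begin{proof}
Write $\Pi=\Pi_{J,c}$. If $P$ is evasive for $(J,c)$, then $gP$ is evasive for $(gJg^{-1},c)$. So we may assume that $z_0,Jz_0,J^2z_0$ is the standard basis and that $(t,v)$ denotes the point $z_0+tJz_0+vJ^2z_0$. Then $\varphi_c(\theta_J(t,u)z_0)=u-f_c(t)$, so $\varphi_c$ is invariant under $\Pi$.

No other projective transformation preserves $\varphi_c$. Indeed, such a transformation preserves the line of poles, so it is affine. It preserves the leading form of $\varphi_c$, so it sends $t$ to $\mu t+t_0$. The coefficient of $t^3$ gives $\mu=1$, and then $t_0$ determines the transformation. Thus the cosets $\Pi g$, of which there are at most $q^7$, correspond bijectively to the functions $\varphi_c\circ g$.

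Let $C$ contain each element of $F$ independently with probability $q^{-\delta}$, and let $P$ be the set of affine points $z$ with $\varphi_c(z)\in C$. With probability $1-o(1)$ we have $|P|=q|C|\geq q^{2-\delta}/2$.

Suppose that $P$ is not evasive. Then, for some generic tuple, more than $m_0$ of the functions $\varphi_c\circ g$ map all $p_i$ into $C$. We choose $m_1$ of them one at a time. At each step, the functions already chosen take at most $sm_1$ values on the $p_i$. By (G2), at most $(s^2m_1)^{25}=m_0$ functions map $25$ or more of the $p_i$ to these values. By (G1), any other function contributes at least $s-36$ new values. Hence we find $m_1$ functions that take at least $m_1(s-36)$ distinct values on the tuple, all of them in $C$. By the union bound, this has probability at most
\[q^{2s}\,q^{7m_1}\,q^{-\delta m_1(s-36)}\leq q^{2s-0.1m_1}=o(1).\qedhere\]
\end{proof}

\subsection{The class $\cC$}
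Let $\cC$ be the class of configurations $(F,P,L)$ for which there are a member $(F,c,A)$ of $\cM$, a frame $(J,c)$, and a line $\omega_0$ with $\omega_0J^2\neq0$, such that $P$ is evasive for $(J,c)$ and
\begin{equation}\label{eq:lines}
L=\{\omega_0\theta_J(x,y):\,(x,y)\in A\}.
\end{equation}
This class is closed under projective transformations.

\begin{proof}[Proof of \Cref{prop:configurations}]
For (i), take a triple from \Cref{prop:triples}(i) with $q$ large, any $J$ and $\omega_0$, and a set $P$ from \Cref{lem:evasive}. Choose $m$ points of $P$ and $m$ lines of $L$. Each of these lines contains exactly $q$ of the $q^2$ points $z$ with $J^2z\neq0$. So if we move the points by a uniformly random matrix $\theta=\theta_J(t,u)$, the expected number of incidences is $m^2/q$. Since $\theta$ commutes with $J$, we have $(F,\theta P,L)\in\cC$ for every $\theta$.

For (ii), let $|P|,|L|\geq C_1q^{2-\delta}$. By taking $C_1$ large we may assume that $q$ is large. For a fixed $g\in\PGL_3(F)$, at least half of the tuples $(z_1,\dots,z_s)\in P^s$ are such that $(g^{-1}z_1,\dots,g^{-1}z_s)$ is generic. To see this, choose the points one at a time. At each step, only $O(q)$ choices lead to a point at infinity or make the partially evaluated polynomial $\Delta$ identically zero. As there are at most $q^{2s}$ generic tuples, some generic tuple $(p_1,\dots,p_s)$ is mapped into $P$ by at least
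\[\frac{|\PGL_3(F)|\,|P|^s}{2q^{2s}}\geq\frac{q^{8-\delta s}}4\geq\frac{\sqrt q}4\]
projective transformations. Let $g_1,\dots,g_\ell$ be matrices representing $\ell=81m_0+1$ of them. Let $\mathcal I$ be the set of $6$-tuples of indices whose matrices are fitted by a frame.

Fix $\iota\in\mathcal I$, and let $(J,c)$ be its frame. All but at most $q+1$ lines of $L$ satisfy $\omega J^2\neq0$. These lines have the form~\eqref{eq:lines} for a set $A$ with $|A|>q^{2-\delta}$. By \Cref{prop:triples}(ii), the triple $(F,c,A)$ satisfies a pattern $\Psi_\iota$ of length at most $N_0$ that no member of $\cM$ satisfies. In $\Psi_\iota$, replace every statement $(x,y)\in A-A$ by the statement that there are $\omega,\omega'\in L$ with $\omega'$ proportional to $\omega\theta_J(x,y)$. This gives a formula $\Psi'_\iota(J,c)$ that is true in $(F,P,L)$.

Consider the pattern saying that there are a generic tuple $(p_1,\dots,p_s)$ and pairwise non-proportional invertible matrices $g_1,\dots,g_\ell$ such that
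\begin{itemize}
\item $g_jp_i\in P$ for all $i$ and $j$;
\item for $\iota\notin\mathcal I$, no frame fits the matrices indexed by $\iota$;
\item for $\iota\in\mathcal I$, some frame $(J,c)$ fits the matrices indexed by $\iota$ and satisfies $\Psi'_\iota(J,c)$.
\end{itemize}
The second item is quantifier-free by the remark after \Cref{lem:unique}. So this is a pattern of bounded length, and $(F,P,L)$ satisfies it.

Suppose that a member of $\cC$ satisfies it too, and let $(J^*,c^*)$ be the frame used to define this member. By evasiveness, $82$ of the witnessing matrices lie in one coset of $\Pi_{J^*,c^*}$. Since $82$ distinct field elements span a space of dimension at least $5$ over $\GF_3$, the frame $(J^*,c^*)$ fits six of these matrices. Their $6$-tuple of indices $\iota$ must lie in $\mathcal I$, and by \Cref{lem:unique} the frame in the third item is $(J^*,c^*)$. So $\Psi'_\iota(J^*,c^*)$ holds. By~\eqref{eq:lines}, the underlying member of $\cM$ satisfies $\Psi_\iota$, a contradiction.
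\end{proof}

\section{Graphs that locally embed in projective planes}\label{sec:field}

The result of this section does not depend on $\delta$.

\begin{prop}\label{prop:field}
There is an absolute constant $\varepsilon_0>0$ such that for every $N_2$ there is $N$ for which the following holds when $n$ is sufficiently large. Let $G$ be a $d$-regular bipartite graph with $n$ points and $n$ lines, where $d\geq n^{1/2-\varepsilon_0}$. Suppose that every connected subgraph of $G$ with at most $N$ vertices has a realisation. Then there is a configuration $(F,P,L)$ such that
\begin{enumerate}[(i)]
\item $q\leq4n/d$ and $|P|,|L|\geq qd/4$;
\item for every pattern of length at most $N_2$ satisfied by $(F,P,L)$, there is a connected subgraph of $G$ with at most $N$ vertices such that the image of each of its realisations satisfies the pattern after a suitable projective transformation.
\end{enumerate}
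\end{prop}

The graph $G$ is $C_4$-free, so $K=4n/d^2$ is at least $2$. We write $x\lesssim y$, or $y\gtrsim x$, if $x\leq K^Cy$ for an absolute constant $C$. In particular, $n\lesssim d^2$. The proof involves only finitely many such constants. By choosing $\varepsilon_0$ small and $n$ large, we may therefore assume that every factor $K^C$ that occurs is at most $d^{1/10}$.

Below we fix a line $\ell_\infty$ of $G$. A statement is \emph{forced} if it holds in every realisation of some connected subgraph that contains $\ell_\infty$ and has boundedly many vertices. The bounds are absolute constants, except in the last paragraph of this section, where they depend on $N_2$. We take $N$ larger than all of them. Taking unions of subgraphs shows that a consequence of boundedly many forced statements is forced. Since these unions have realisations, boundedly many forced statements never contradict each other.

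\subsection{A grid}
There are $d(d-1)^2\geq2n$ paths of length $3$ starting at any given line. Two distinct such paths with the same endpoint form a $6$-cycle. By convexity, $G$ contains $\gtrsim d^6$ labelled $6$-cycles. So some path $o_1\ell_\infty o_2$, with $\ell_\infty$ a line, lies in $\gtrsim d^2$ of them.

Let $X=N(o_1)\setminus\{\ell_\infty\}$ and $Y=N(o_2)\setminus\{\ell_\infty\}$. Let $S$ be the set of points opposite to $\ell_\infty$ in these $6$-cycles. Each $p\in S$ has unique neighbours $x(p)\in X$ and $y(p)\in Y$, and it is determined by them. Hence $|S|\gtrsim d^2$.

Every $p\in S$ has $d-2$ neighbours outside $X\cup Y\cup\{\ell_\infty\}$. By convexity, there are $\gtrsim d^5$ tuples $(\ell,p_0,p_1,p)$ in which $\ell$ is such a line and $p_0,p_1,p$ are distinct neighbours of $\ell$ in $S$. The lines $x(p_0),x(p_1),x(p)$ are distinct, as $G$ is $C_4$-free. Fix $x_0,x_1\in X$ such that $\gtrsim d^3$ of the tuples have $x(p_0)=x_0$ and $x(p_1)=x_1$.

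In a realisation we use affine coordinates in which $\ell_\infty$ is at infinity, the lines of $X$ are vertical, and the lines of $Y$ are horizontal. We normalise them so that $x_0,x_1$, and likewise two fixed lines of $Y$, have coordinates $0$ and $1$. From now on we treat each element of $X\cup Y$ as a variable whose value is its coordinate. Distinct elements of $X$ are forced to have distinct values, and the same is true for $Y$.

For $x\in X$, let $E_x\subseteq Y\times Y$ be the set of pairs $(y(p_0),y(p_1))$ over the chosen tuples with $x(p)=x$. A tuple is determined by $x$ and this pair. So there is a set $X_1\subseteq X\setminus\{x_0,x_1\}$ of size $\gtrsim d$ with $|E_x|\gtrsim d^2$ for all $x\in X_1$. Each $(y,y')\in E_x$ comes from its own line $\ell$ of $G$, which is forced to pass through $(0,y)$ and $(1,y')$. With $w=y(p)\in Y$, it is forced that
\begin{equation}\label{eq:cell}
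y+\lambda_xy'=\frac w{1-x},\qquad\text{where }\lambda_x=\frac x{1-x}.
\end{equation}
The $\lambda_x$ with $x\in X_1$ are forced to be non-zero and distinct.

\subsection{Local sumset estimates}
An \emph{expression} is a rational function of boundedly many variables, of bounded complexity, whose denominators are forced to be non-zero. We consider indexed families of expressions, and $U\pm V$ is indexed by pairs. We write $\|U\|\lesssim m$ if $U$ can be partitioned into $\lesssim m$ classes such that expressions in the same class are forced to be equal. A family is \emph{large} if it has $\gtrsim d$ members and these are forced to be pairwise distinct. All implicit bounds are uniform over the members of a family.

We repeatedly use the following observation.
\begin{itemize}
\item[$(*)$] Suppose that each member of $U$ has $\gtrsim r$ \emph{representations} in a set of size $\lesssim m$, and that members with a common representation are forced to be equal. Then $\|U\|\lesssim m/r$.
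\end{itemize}
To prove it, take a maximal subfamily whose sets of representations are pairwise disjoint. Every member of $U$ shares a representation with a member of this subfamily.

As a first application, if $V$ is large, then
\begin{equation}\label{eq:triangle}
\|U-V\|\lesssim d\ \text{ and }\ \|V-W\|\lesssim d\qquad\text{imply}\qquad\|U-W\|\lesssim d.
\end{equation}
Here we represent $u-w$ by the classes of $u-v$ and $v-w$, for any $v\in V$. Different choices of $v$ give different classes of $u-v$, so $(*)$ applies.

We write $U\approx V$ if both families are large and $\|U-V\|\lesssim d$. This relation is symmetric and, by~\eqref{eq:triangle}, transitive. It is preserved when both sides are multiplied by an expression forced to be non-zero. If $U\approx V$, then $U\approx U$, and hence $U\approx U'$ for every large subfamily $U'$ of $U$.

\begin{lem}\label{lem:dilates}
There are $x_*\in X_1$, a set $A\subseteq Y$ of size $\gtrsim d$, and a large family $\Lambda$ such that $\|A+A-A\|\lesssim d$ and $\|A-\lambda A\|\lesssim d$ for all $\lambda\in\Lambda$. Moreover, every $a\in A$ is the first coordinate of $\gtrsim d$ pairs in $E_{x_*}$.
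\end{lem}
\begin{proof}
For $x\in X_1$, apply \Cref{lem:bsg} to the bipartite graph $E_x$ to obtain sets $A_x,B_x\subseteq Y$. If $a,b',a',b$ is a walk from $a\in A_x$ to $b\in B_x$, then~\eqref{eq:cell} forces $a+\lambda_xb=(w_1-w_2+w_3)/(1-x)$, where $w_1,w_2,w_3\in Y$ belong to its three edges. Given $a$, the element $w_1$ determines $b'$, and then $w_2$ determines $a'$. So $a+\lambda_xb$ has $\gtrsim d^2$ representations in $Y^3$, and $(*)$ gives $A_x\approx-\lambda_xB_x$. The number of walks also shows that every $a\in A_x$ has degree $\gtrsim d$ in $E_x$.

By the Cauchy--Schwarz inequality for the sets $A_x\times B_x$, there are $x_*\in X_1$ and $X_2\subseteq X_1$ with $|X_2|\gtrsim d$ such that $|A_x\cap A_*|\gtrsim d$ and $|B_x\cap B_*|\gtrsim d$ for all $x\in X_2$. Here the subscript $*$ stands for $x_*$. For $x\in X_2$ we obtain
\[A_*\approx A_x\approx-\lambda_xB_x\approx-\lambda_xB_*\approx(\lambda_x/\lambda_*)A_*.\]
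We let $\Lambda=(\lambda_x/\lambda_*)_{x\in X_2}$.

Now partition $A_*-A_*$ into $\lesssim d$ classes. At least half of the pairs lie in classes of size $\gtrsim d$. So there are $a_0\in A_*$ and $A\subseteq A_*$ with $|A|\geq|A_*|/2$ such that $a-a_0$ lies in such a class for every $a\in A$. If $a_1,a,a_2\in A$ and $b-b'$ is in the class of $a-a_0$, then it is forced that
\[a_1+a-a_2=a_0+(a_1-b')+(b-a_2).\]
The classes of $a_1-b'$ and $b-a_2$ determine $b'$ and $b$. This gives $\gtrsim d$ representations by pairs of classes, so $\|A+A-A\|\lesssim d$ by $(*)$.
\end{proof}

\subsection{The field}
We call an expression $\lambda$ \emph{good} if $\|A-\lambda A\|\lesssim d$. In this case, by convexity, there are $\gtrsim d^3$ quadruples $(a,a',b,b')\in A^4$ with $(a,b)\neq(a',b')$ such that $a-\lambda b$ and $a'-\lambda b'$ lie in the same class. We have $b\neq b'$, since otherwise $a=a'$ would be forced. So for each of these quadruples it is forced that
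\begin{equation}\label{eq:ratio}
\lambda=\frac{a-a'}{b-b'}.
\end{equation}
This has two consequences. First, a good expression is forced to be zero or forced to be non-zero. Second, by $(*)$, every family $U$ of good expressions satisfies $\|U\|\lesssim d$.

Let $\lambda$ and $\mu$ be good. Since $\|(A-A)-A\|\lesssim d$, applying~\eqref{eq:triangle} with $V=A$ gives $\|(A-A)-\lambda A\|\lesssim d$. Applying it again gives $\|(A-\lambda A)-\mu A\|\lesssim d$. Hence $\lambda+\mu$ is good, and so is $-\lambda=\lambda+\lambda$. If $\lambda$ and $\mu$ are forced to be non-zero, then $A\approx\lambda A\approx\lambda\mu A$ and $\lambda^{-1}A\approx A$, so $\lambda\mu$ and $\lambda^{-1}$ are good. If one of them is forced to be zero, then $\lambda\mu$ is trivially good. Thus a bounded number of field operations preserves goodness.

Let $\cQ$ be the family of expressions $(\lambda_1-\lambda_2)/(\lambda_3-\lambda_4)$, where $\lambda_1,\dots,\lambda_4$ are members of $\Lambda$ and the last two are distinct. Its members are good. Let $r$ be the sum, difference, product or quotient of two of them, where a divisor must be forced to be non-zero. Then $\Lambda-r\Lambda$ consists of $\gtrsim d^2$ good expressions, which fall into $\lesssim d$ classes. Two of them lie in the same class, and as in~\eqref{eq:ratio} it follows that $r$ is forced to equal a member of $\cQ$.

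Any two members of $\c Q$ are forced to be equal or forced to be distinct, because their difference is good. Since forced statements are consistent, forced equality is an equivalence relation on $\cQ$. Let $F$ be the set of its classes. By the previous paragraph, the field operations are well defined on $F$. Each instance of a field axiom involves boundedly many elements and can be checked in a realisation, so $F$ is a field of characteristic $3$. We have $q\lesssim d$ as $\cQ$ consists of good expressions, and $q\geq|\Lambda|\gtrsim d$.

We identify each element of $F$ with a representative in $\cQ$. By construction, every polynomial equation or inequation of bounded complexity that holds between elements of $F$ is forced.

\subsection{Placing the vertices}
Distinct elements of $F$ have disjoint sets of quadruples in~\eqref{eq:ratio}, so $\gtrsim d^4$ quadruples occur in total. Fixing $a',b,b'$ and writing $v=b-b'$, we obtain a set $A_1\subseteq A$ of size $\gtrsim d$ and a map $f:A_1\to F$ such that $a=a'+vf(a)$ is forced for all $a\in A_1$.

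There are $\gtrsim d^2$ pairs $(a,y)\in E_{x_*}$ with $a\in A_1$. We discard the elements $y$ whose number of such pairs is less than half of the average over $Y$. For each remaining $y$, its pairs give $\gtrsim d$ distinct elements $w\in Y$ in~\eqref{eq:cell}. A maximal collection of elements $y$ with pairwise disjoint sets of $w$ therefore has size $\lesssim1$. Every remaining $y$ shares some $w$ with an element $y_0$ of this collection, and then~\eqref{eq:cell} forces
\[y=y_0+v\lambda_*^{-1}f'(y)\qquad\text{for some }f'(y)\in F.\]
For one choice of $y_0$, this applies to $\gtrsim d^2$ of the pairs $(a,y)$. Let $L_0$ be the set of the corresponding lines of $G$.

In a realisation, there is a projective coordinate system in which the line through $(0,a'+vt)$ and $(1,y_0+v\lambda_*^{-1}t')$ has coordinates $(t,t',1)$ for all $t,t'$. We call it \emph{standard}. A vertex of $G$ is \emph{placed} at a non-zero vector in $F^3$ if this vector is forced to give its standard coordinates, up to a scalar. All lines of $L_0$ are placed.

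Since equations and inequations in $F$ are forced, distinct placed vertices of the same part are placed at non-proportional vectors, and adjacent placed vertices are placed at an incident pair. Moreover, a vertex with two placed neighbours is placed at the cross product of their vectors. Let $P$ be the set of points with at least two neighbours in $L_0$, and let $L$ be the set of lines with at least two neighbours in $P$. All these vertices are placed, so we may regard $(F,P,L)$ as a configuration.

All but at most $n$ of the $d|L_0|\gtrsim d^3$ edges at $L_0$ end in $P$. So \Cref{lem:mixing} gives
\[\frac{d|L_0|}2\leq\frac{|P||L_0|}q+\sqrt{q|P||L_0|}.\]
As $q\lesssim d$, $|P|\lesssim d^2$ and $|L_0|\gtrsim d^2$, the last term is at most $d|L_0|/4$. Hence $|P|\geq qd/4$, and in particular $q\leq4n/d$. Now $|P|\gtrsim d^2$, so the same argument with $P$ in place of $L_0$ gives $|L|\geq qd/4$. This proves (i).

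For (ii), take witnesses in $F$ for the pattern. The equations and inequations that they satisfy are forced. A membership statement says that three witnesses form a non-zero multiple of the vector of some placed vertex, so they are forced to give the standard coordinates of this vertex. Let $\Gamma$ be the union of the subgraphs that force these boundedly many statements. In any realisation of $\Gamma$, the values of the witnesses show that the image, written in standard coordinates, satisfies the pattern. This completes the proof of \Cref{prop:field}.\qed

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of \Cref{thm:main}]
Let $\varepsilon=\min\{\varepsilon_0,1/400\}$, and let $\alpha\in(3/2-\varepsilon,3/2)$ be lower semicomputable. Define $\delta$ by
\[\alpha=2-\frac1{2-\delta}.\]
Then $0<\delta<1/100$ and $-\delta$ is lower semicomputable. Let $\cC$, $N_1$ and $C_1$ be given by \Cref{prop:configurations}. Choose $N_2$ large enough for the conjunction of two patterns of length at most $N_1$, and let $N$ be given by \Cref{prop:field}. Let $\cF$ be the family of all connected bipartite graphs with at most $N$ vertices that are not contained in the incidence graph of any member of $\cC$.

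For the lower bound, fix $\delta'\in(\delta,1)$. \Cref{prop:configurations}(i) gives $\cF$-free graphs with $2m$ vertices and at least $m^2/q=\Omega(m^{2-1/(2-\delta')})$ edges, for a sequence of values of $m$ with bounded ratios. Adding isolated vertices, we obtain $\ex(n,\cF)=\Omega(n^{2-1/(2-\delta')})$. Letting $\delta'$ tend to $\delta$ gives $\ex(n,\cF)\geq n^{\alpha-o(1)}$.

Suppose that the upper bound fails, and let $C$ be a large constant. By passing to a bipartite subgraph and applying \Cref{lem:regular}, we find an $\cF$-free $d$-regular bipartite graph $G$ with $n$ vertices in each part, where $n$ is arbitrarily large and $d\geq Cn^{\alpha-1}$. We call its parts points and lines. Every connected subgraph with at most $N$ vertices is contained in the incidence graph of a member of $\cC$. So it has a realisation inside this member or inside its dual.

Let $(F,P,L)$ be given by \Cref{prop:field}. Since $n\geq qd/4$, we have $d\geq C(qd/4)^{\alpha-1}$. As $(\alpha-1)/(2-\alpha)=1-\delta$ and $C$ is large, this gives $d\geq4C_1q^{1-\delta}$. Hence $|P|,|L|\geq C_1q^{2-\delta}$.

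We apply \Cref{prop:configurations}(ii) to $(F,P,L)$ and to its dual. The first application gives a pattern that is satisfied by no member of $\cC$. After exchanging points and lines, the second gives a pattern that is satisfied by no dual of a member of $\cC$. Both are satisfied by $(F,P,L)$. Let $\Gamma$ be the subgraph that \Cref{prop:field}(ii) provides for their conjunction. It has a realisation inside a member of $\cC$ or inside the dual of one. Since $\cC$ is closed under projective transformations, some member of $\cC$, or the dual of some member, satisfies both patterns. This is a contradiction.
\end{proof}

\begin{proof}[Proof of \Cref{cor:undecidable}]
Let $H\subseteq\mathbb N$ be recursively enumerable but not recursive. Then $\sum_{i\in H}4^{-i}$ is lower semicomputable and not computable. Adding a suitable rational number to a small positive rational multiple of it, we obtain such a number $\alpha$ in $(3/2-\varepsilon,3/2)$. Let $\cF$ be given by \Cref{thm:main}. For rational $r$, we have $\ex(n,\cF)=O(n^r)$ if and only if $r>\alpha$. An algorithm deciding this would compute $\alpha$.
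\end{proof}

\begin{proof}[Proof of \Cref{cor:complexes}]
Regard the members of $\cF$ and the graph $K_3$ as $1$-dimensional simplicial complexes. A complex avoiding all of them has no edge of size $3$, so it consists of the empty set, $n$ singletons, and the edges of an $(\cF\cup\{K_3\})$-free graph. Every $\cF$-free graph has a bipartite subgraph with at least half of its edges. Hence the extremal number of this family of complexes is $\Theta(\ex(n,\cF))$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\subsection{The set of all exponents}
We have not tried to optimise $\varepsilon$. The restriction to a short interval comes mainly from \Cref{prop:field}, where the graph must be nearly as dense as a projective plane.

\begin{prob}
Is every lower semicomputable number in $[1,2]$ the exponent of a finite family of graphs?
\end{prob}

Since $\ex(n,\cF)$ is a computable function of $n$, every exponent of a finite family is the limit of a computable sequence of rational numbers. On our interval, the exponents therefore include the suprema of such sequences and are included in their limits. Our method does not go beyond suprema, because a structure stored in one field can be stored again in arbitrarily large fields.

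\begin{quest}
Is the exponent of a finite family of graphs, when it exists, always lower semicomputable?
\end{quest}

\subsection{The exact order and single complexes}
Each construction in \Cref{sec:triples} uses one rational approximation to $\rho$, and better approximations require larger subfields $E$. This is the source of the $o(1)$ in \Cref{thm:main}. It would be interesting to know whether it can be removed when $\alpha$ is efficiently computable. It is also natural to ask whether the family can be replaced by one complex, in the spirit of the question from~\cite{AGLP}.

\begin{quest}
Is there a single simplicial complex whose exponent is not computable? Is there a single simplicial complex $\FF$ with $\ex(n,\FF)=\Theta(n^t)$ for an irrational algebraic number $t$?
\end{quest}

\end{document}
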